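\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newcommand{\ot}{\mathbin{\bar\otimes}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\F}{\mathsf F}
\newcommand{\bk}{\mathbf k}
\newcommand{\cE}{\mathcal E}

\title{Prime factorization of von Neumann factors is not unique}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n\geq 3$ we construct a full factor with separable predual which is a tensor product of two prime factors and also of $n$ prime factors. More precisely, we attach a full factor of type III$_1$ to each finite list of integers with sum zero, and we show that its tensor decompositions correspond exactly to the sublists with sum zero. Consequently every nonempty finite subset of $\{2,3,\dots\}$ is the set of lengths of the prime factorizations of some full factor. The examples are crossed products of the injective III$_1$ factor by products of free groups. The obstruction to splitting them is the central charge of a conformal net.
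\end{abstract}

\maketitle

\section{Introduction}

A factor which is not of type I is \emph{prime} if, whenever it is written as $A\ot B$, one of $A$ and $B$ is of type I. The first examples were the factors of free groups, treated by Popa \cite{Po83} for uncountably many generators and by Ge \cite{Ge98} in the separable case. Shlyakhtenko \cite{Sh00} found examples of type III. Ozawa's C$^*$-algebraic method \cite{Oz04}, Peterson's derivations \cite{Pe09} and Popa's spectral gap principle \cite{Po07} then produced prime factors in abundance. Ozawa and Popa \cite{OP04} proved the first unique prime factorization theorem, for tensor products of factors of hyperbolic groups. Such theorems are now known for many II$_1$ factors \cite{Pe09,Ho16,CdSS18,DHI19,Su19,Is20} and many factors of type III \cite{HI17,HMV19,IM22}.

Each of these theorems assumes some form of negative curvature or rigidity. They leave open whether any assumption is needed:
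\begin{quote}
If $P_1\ot\cdots\ot P_m\cong Q_1\ot\cdots\ot Q_n$ and all these factors are prime, is $m=n$, and is $P_i$ stably isomorphic to $Q_i$ after reordering?
\end{quote}
Two negative results come close to this question. Hoff \cite{Ho16} observed that central sequences can destroy uniqueness up to \emph{unitary} conjugacy, but his decompositions differ by an automorphism and so involve the same primes. Isono and Marrakchi \cite{IM22} constructed full factors which have no prime factorization at all. To our knowledge, no factor with two non-isomorphic prime factorizations was known.

\subsection{Statements of main results}
We answer the question negatively, even for full factors. All von Neumann algebras in this paper have separable predual.

\begin{thm}\label{A}
For every $n\geq3$ there are prime full factors $P_1,P_2,Q_1,\dots,Q_n$ of type \textup{III}$_1$ such that
\[
P_1\ot P_2\;\cong\;Q_1\ot Q_2\ot\cdots\ot Q_n .
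\]
\end{thm}

In \cite{DHI19,CdSS18,Su19}, all tensor decompositions of certain factors $L(\Gamma)$ are parametrized by the direct product decompositions of $\Gamma$. Theorem \ref{A} follows from a classification of the same kind for crossed products by a product $\Gamma_1\times\cdots\times\Gamma_n$ of free groups. The new feature is that each $\Gamma_i$ carries an integer $k_i$, and a splitting of the group is realized only when these integers cancel on each side. For a list $\bk=(k_1,\dots,k_n)$, call $S\subset\{1,\dots,n\}$ \emph{neutral} if $\sum_{i\in S}k_i=0$, and write $\bk_S=(k_i)_{i\in S}$.

\begin{thm}\label{B}
To each nonempty finite list $\bk$ of integers with sum zero one can attach a full factor $P(\bk)$ of type \textup{III}$_1$, independent of the order of the list, so that the following hold, with the convention $P(\emptyset)=\mathbb C$.
\begin{enumerate}
\item Every neutral set $S$ gives a decomposition $P(\bk)=P_S\ot P_{S^c}$ with $P_S\cong P(\bk_S)$ and $P_{S^c}\cong P(\bk_{S^c})$.
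\item If $P(\bk)=A\ot B$, there is exactly one neutral set $S$ such that $A$ is stably unitarily conjugate to $P_S$. Moreover $B$ is then stably unitarily conjugate to $P_{S^c}$.
\end{enumerate}
\end{thm}

For instance, all five factors in
\[
P(2,-1,-1)\ot P(-2,1,1)\;\cong\;P(2,-2)\ot P(1,-1)\ot P(1,-1)
\]
are prime.

Following Isono \cite{Is20}, call a prime factor $P$ \emph{strongly prime} if, whenever $P\ot N=A\ot B$, it is stably unitarily conjugate to a tensor factor of $A$ or of $B$. This is the analogue of Euclid's lemma.

\begin{cor}\label{C}
\begin{enumerate}
\item For every nonempty finite set $\mathcal L\subset\{2,3,\dots\}$ there is a full factor which is a tensor product of $m$ prime factors if and only if $m\in\mathcal L$.
\item The full factor $P(1,-1)$ is prime but not strongly prime.
\item For every $n\ge2$ there is a prime full factor whose tensor product with the injective \textup{III}$_1$ factor is a tensor product of $n$ non-injective factors.
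\end{enumerate}
\end{cor}

Our building block is the algebra $R$ which a holomorphic conformal net assigns to an interval. We think of it as a wire with a left end and a right end. Two wires can exchange their left ends, by an automorphism of $R\ot R$. On the other hand, translating only the left end of a wire rescales a certain weight, at a rate proportional to the central charge, and this prevents the wire from being cut. We attach the ends of the wires to free groups, which remove all central sequences. Exchanging ends gives part (1) of Theorem \ref{B}. For part (2) we show that a tensor decomposition must partition the free groups, and that equally many wires must cross the partition in the two directions.

The method of locating tensor factors through flip automorphisms and the bimodule characterization of fullness is due to Isono and Marrakchi \cite{IM22}, building on \cite{BMO20}. Proposition \ref{dich} is Ozawa's argument \cite{Oz04} combined with a theorem of Isono \cite{Is25}. The principle that a chiral central charge obstructs tensor factorization comes from physics, see \cite{HOW21}. Lemma \ref{kappa} is an operator algebraic counterpart of the modular commutator of \cite{KSKA22,ZSSLK22}, and a related obstruction, which sees the central charge modulo $24$, appears in \cite{Bi19}. Since our obstruction is read off from the modular group, the construction gives no II$_1$ factors. For those the question above remains open.

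\section{Von Neumann algebras and conformal nets}

\subsection{Modular theory}
Weights are faithful, normal and semifinite. For automorphisms, $\alpha\equiv\beta$ means that $\alpha\beta^{-1}$ is inner. We use the standard properties of Connes' cocycles \cite[Chapter VIII]{Ta03}: the chain rule, the identity $\sigma^\psi_t=\Ad[D\psi:D\phi]_t\circ\sigma^\phi_t$, and
\begin{gather*}
[D(\psi\circ\alpha^{-1}):D(\phi\circ\alpha^{-1})]_t=\alpha([D\psi:D\phi]_t),\\
[D(\lambda\psi):D\psi]_t=\lambda^{it},\qquad [D(\phi\circ\Ad u^*):D\phi]_t=u\sigma^\phi_t(u^*).
\end{gather*}
Every continuous unitary $\sigma^\phi$-cocycle has the form $[D\psi:D\phi]$. Two weights on a factor with the same modular group are proportional. For every automorphism $\alpha$,
\begin{equation}\label{central}
\sigma^\phi_t\,\alpha\,\sigma^\phi_{-t}\equiv\alpha .
\end{equation}

\subsection{Tensor factors and fullness}
Let $M$ be a factor and $\mathbb B=\mathcal B(\ell^2)$. A subfactor $A\subset M$ is a \emph{tensor factor} if $M=A\ot(A'\cap M)$. Two tensor factors are \emph{stably unitarily conjugate}, written $A_1\sim A_2$, if $A_1\ot\mathbb B\otimes1$ and $A_2\ot\mathbb B\otimes1$ are unitarily conjugate in $M\ot\mathbb B\ot\mathbb B$. We write $\F$ for the flip of any tensor square. If $M=A\ot B$, then $\F_A\in\Aut(M\ot M)$ exchanges the two copies of $A$ and fixes both copies of $B$. The homomorphism $\Out(A)\times\Out(B)\to\Out(M)$ is injective. As usual, $\prec_M$ denotes Popa's intertwining relation.

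\begin{prop}[Section 3 in \cite{IM22}]\label{flip}
Two tensor factors satisfy $A_1\sim A_2$ if and only if $\F_{A_1}\equiv\F_{A_2}$. In that case $A_1\prec_M A_2$.
\end{prop}

A bounded sequence $(x_m)$ in $M$ is \emph{centralizing} if $\|x_m\xi-\xi x_m\|\to0$ for all $\xi\in L^2(M)$. Then $[x_m,y]\to0$ $*$-strongly for all $y\in M$. The factor $M$ is \emph{full} if every centralizing sequence differs from a scalar sequence by one tending $*$-strongly to $0$ \cite{Co74}. Tensor factors of full factors are full, and so is the tensor product of two full factors \cite{HMV19}.

\subsection{Bimodules}
An $M$-$N$ bimodule $H$ gives a representation $\pi_H$ of $M\odot N^{\op}$. We write $H\subset_w H'$ if $\|\pi_H(\cdot)\|\le\|\pi_{H'}(\cdot)\|$, and $H\sim_wH'$ if these norms are equal. Weak containment is preserved by restriction, by fusion and by exterior tensor products; see \cite{AD95} for background.

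\begin{prop}[Proposition 3.2 in \cite{BMO20}]\label{bmo}
If $M$ is a full factor and $H$ is an $M$-$M$ bimodule with $H\sim_wL^2(M)$, then $H$ contains $L^2(M)$.
\end{prop}

For $\gamma\in\Aut(N)$, let ${}_\gamma L^2(N)$ be $L^2(N)$ with the left action composed with $\gamma$. Call $\gamma$ \emph{weakly inner} if ${}_\gamma L^2(N)\sim_wL^2(N)$. Weakly inner automorphisms form a group, and they stay weakly inner after tensoring with an identity map. Every automorphism of an injective factor is weakly inner, because all nonzero bimodules over such a factor are weakly equivalent.

\subsection{Conformal nets}
Fix a diffeomorphism covariant net $\mathcal A$ on the circle which is \emph{holomorphic}, that is, split, strongly additive and of $\mu$-index one \cite{KLM01}, and which has central charge $c>0$. The net of the $E_8$ lattice is an example \cite{DX06}. Write the circle as $\mathbb R\cup\{\infty\}$, with projective coordinate $u$. On the interval $\mathbb I=\{0<u<\infty\}$ we use the coordinate $x\in\mathbb R$ given by $u=e^{-2\pi x}$. Put $R=\mathcal A(\mathbb I)$, and let $R(J)\subset R$ be the algebra of an interval $J$ of values of $x$. Let $\Omega$ be the vacuum vector, $\omega$ its state on $R$, and $\sigma=\sigma^\omega$.

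We need only the following four facts. For the first two see \cite{GF93,KLM01}, and for the third \cite{CW05,FH05}.

\begin{enumerate}
\item[(N1)] $R$ is the injective factor of type III$_1$, its commutant is the algebra of the complementary interval, and $\Omega$ is cyclic and separating for it. We have $\sigma_t(R(J))=R(J+t)$, and $\sigma_t(a)\to\omega(a)1$ $\sigma$-weakly as $|t|\to\infty$.
\item[(N2)] The algebras $R(J)$ with $J$ bounded generate $R$. For each $x$, the algebras $R(-\infty,x)$ and $R(x,\infty)$ generate $R$, and each is the relative commutant of the other.
\item[(N3)] A diffeomorphism $\rho$ is implemented by a unitary $U(\rho)$, unique up to a phase, and the restriction of $\Ad U(\rho)$ to the algebra of an interval depends only on the restriction of $\rho$ to that interval. The flow of a smooth vector field $Y$ is implemented by $e^{itT(Y)}$ with $T(Y)$ self-adjoint. The modular operator of $\Omega$ is $e^{T(X)}$, where $X$ is the M\"obius field equal to $\partial_x$ on $\mathbb I$. There is a subspace $\mathcal D\ni\Omega$, invariant under all $U(\rho)$, on which $T(Y)$ is defined and linear in $Y$. If $\rho$ fixes $0$ and $\infty$, and $Y=Y(u)\partial_u$ has compact support in $\mathbb I$, then
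\[
\langle T(Y)U(\rho)^*\Omega,U(\rho)^*\Omega\rangle=c_0\int_0^\infty\{\rho,u\}\,Y(u)\,du .
\]
Here $\{\rho,u\}$ is the Schwarzian derivative and $c_0$ is a nonzero universal multiple of $c$.
\item[(N4)] There is $s\in\Aut(R\ot R)$ which agrees with $\F$ on $R(-\infty,-1)^{\ot2}$ and with the identity on $R(1,\infty)^{\ot2}$.
\end{enumerate}

Fact (N4) is a special case of a theorem of M\"uger \cite{Mu05}. If a finite group acts faithfully on a completely rational net, then for each group element $g$ the squared dimensions of the irreducible $g$-twisted sectors add up to the $\mu$-index. For the flip of $\mathcal A\otimes\mathcal A$ there is thus a twisted sector of dimension one. After removing a point outside $\overline{\mathbb I}$ from the circle, it is represented by an automorphism which is trivial on one side of $\{-1<x<1\}$, is the flip on the other side, and preserves $R\ot R$. Composing with $\F$ if necessary gives $s$.

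Put $\bar s=\F s^{-1}$. It is the identity on $R(-\infty,-1)^{\ot2}$ and the flip on $R(1,\infty)^{\ot2}$. Let $s_t$ and $\bar s_t$ be the conjugates of $s$ and $\bar s$ by $\sigma_t\otimes\sigma_t$. They have the same properties with $\pm1$ replaced by $t\pm1$.

Let $L$ be a countable set, whose elements we call \emph{wires}, and let $D=(R,\omega)^{\ot L}$. We keep the notation $\omega$ and $\sigma$ for the product state and its modular group. The convergence in (N1) holds on $D$ too. A \emph{region} is a subalgebra $C=\bigotimes_\ell C_\ell$ of $D$ in which each $C_\ell$ is $\mathbb C$, $R$ or the algebra of a half-line, with only finitely many half-lines. By (N2) and the commutation theorem for tensor products, $C^c=C'\cap D$ is a region, $C^{cc}=C$ and $C\vee C^c=D$. An automorphism of $D$ is \emph{supported in} $C$ if it is the identity on $C^c$.

\begin{lem}\label{loc}
Let $\theta\in\Aut(D)$ be supported in a region $C$.
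\begin{enumerate}
\item We have $\theta(C)=C$. If $\theta=\Ad w$ with $w\in D$, then $w\in C$.
\item If $\gamma_1,\gamma_2\in\Aut(D)$ agree on $C$, then $\gamma_1\theta\gamma_1^{-1}=\gamma_2\theta\gamma_2^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) follows from $C^{cc}=C$. In (2), $\gamma_2^{-1}\gamma_1$ is supported in $C^c$. By (1) it commutes with $\theta$ on $C$ and on $C^c$, hence on $D$.
\end{proof}

\section{Intertwining and relative amenability}

For an inclusion $N\subset M$ with expectation, put $K_N=L^2(M)\otimes_NL^2(M)$. If $A\subset M$ is a subfactor with expectation and $A\prec_MN$, then $K_N$ contains $L^2(A)$ as an $A$-$A$ bimodule \cite[Section 2]{IM22}.

\begin{definition}
A subalgebra $B\subset M$ is \emph{amenable relative to} $N$, written $B\lessdot_MN$, if $L^2(M)\subset_wK_N$ as $B$-$M$ bimodules.
\end{definition}

\begin{thm}[Theorem C in \cite{Is25}]\label{isono}
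Let $A,N\subset M$ be unital subalgebras of type \textup{III} with expectation, and let $e_N$ be the Jones projection. If $A\not\prec_MN$, there is a pointwise $\sigma$-weak limit $\Phi$, on $\langle M,N\rangle$, of convex combinations of the maps $\Ad u$ with $u\in\mathcal U(A)$, such that $\Phi$ is normal on $M$ and $\Phi(Me_NM)=0$.
\end{thm}

\begin{prop}\label{dich}
Let $M=N\rtimes\Gamma$ be a factor, where $\Gamma$ is a free group of finite rank. If $M=A\ot B$, then $A\lessdot_MN$ or $B\lessdot_MN$.
\end{prop}

\begin{proof}
Write $K=K_N$. Tensoring $M$, $N$ and $A$ with $R$ replaces $K$ by $K\otimes L^2(R)$, and the conclusion for the new algebras implies it for the old ones. So we may assume that $A$ and $N$ are of type III.

Suppose first that $A\prec_MN$. The sum of all copies of $L^2(A)$ in ${}_AK_A$ is nonzero and invariant under the right action of $B$. It thus has the form $L^2(A)\otimes H$ for a nonzero normal right module $H$ over the factor $B$. Hence ${}_AL^2(M)_M$ is contained in a multiple of $K$, and $A\lessdot_MN$.

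Otherwise take $\Phi$ from Theorem \ref{isono}. Passing to a subnet, extend it to $\mathcal B(L^2(M))$, where it is bimodular over the commutant of $A$. Fix a cyclic and separating unit vector $\xi$, and define a state by $\mu=\langle\Phi(\cdot)\xi,\xi\rangle$. With $\pi=\pi_{L^2(M)}$ we have
\[
\mu(\pi(x\otimes y^{\op}))=\langle\Phi(x)\xi y,\xi\rangle .
\]
This expression is separately normal in $x$ and $y$, and it equals $\langle x\xi y,\xi\rangle$ for $x\in B$. To get $B\lessdot_MN$ it is therefore enough to prove
\begin{equation}\label{AO}
|\mu(\pi(z))|\le\|\pi_K(z)\|\qquad\text{for all } z\in M\odot M^{\op}.
\end{equation}

Identify $K$ with $\ell^2(\Gamma)\otimes L^2(M)$, where $au_g\cdot(\delta_h\otimes\zeta)\cdot y=\delta_{gh}\otimes au_g\zeta y$ for $a\in N$. Let $p_g=u_ge_Nu_g^*$, so that $\mu(p_g)=0$. As in \cite{AO75}, let $\eta_g\in\ell^2(\Gamma)$ be the normalized indicator function of the geodesic from $1$ to $g$, and define an isometry $V:L^2(M)\to K$ by $V\zeta=\eta_g\otimes\zeta$ for $\zeta\in p_gL^2(M)$. For fixed $h,k\in\Gamma$ we have $\|\lambda_h\eta_g-\eta_{hgk}\|\to0$ as $g\to\infty$. Let $M_0$ be the algebraic crossed product. It follows that, for $z\in M_0\odot M_0^{\op}$,
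\[
\Big\|\big(V^*\pi_K(z)V-\pi(z)\big)\Big(1-\sum_{|g|\le r}p_g\Big)\Big\|\to0\qquad\text{as } r\to\infty.
\]
Thus $\mu(\pi(z))=\mu(V^*\pi_K(z)V)$, which proves \eqref{AO} for these $z$.

By \cite{DH85} there are finitely supported real symmetric functions $\chi_m$ on $\Gamma$, tending pointwise to $1$, such that $\chi_m(gh^{-1})=\langle v_m(h),w_m(g)\rangle$ for maps $v_m,w_m$ into the unit ball of a Hilbert space. The multipliers $T_m(au_g)=\chi_m(g)au_g$ are normal maps $M\to M_0$, and they tend to the identity pointwise $\sigma$-weakly. Put $S_v(\delta_h\otimes\zeta)=v(h)\otimes\delta_h\otimes\zeta$. Then
\[
\pi_K((T_m\otimes\id)(z))=S_{w_m}^*(1\otimes\pi_K(z))S_{v_m}.
\]
So $T_m\otimes\id$ is contractive for the norm $\|\pi_K(\cdot)\|$. Since $K$ is isomorphic to its conjugate, the same holds for $\id\otimes T_l^{\op}$. Apply \eqref{AO} to $(T_m\otimes T_l^{\op})(z)$, and let $l\to\infty$ and then $m\to\infty$. Separate normality gives \eqref{AO} for every $z$.
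\end{proof}

The next lemma converts relative amenability into an exact statement about automorphisms.

\begin{lem}\label{inner}
Let $M=A\ot B$ be a factor, with $A$ properly infinite and $B$ full. Let $N\subset M$ be a subalgebra with expectation such that $K_N\subset_wL^2(M)$ and $B\lessdot_MN$. Suppose that $\gamma\in\Aut(M)$ restricts to a weakly inner automorphism of $N$. Then $\gamma\equiv\gamma_0\otimes\id_B$ for some $\gamma_0\in\Aut(A)$.
\end{lem}

\begin{proof}
Put $H={}_\gamma L^2(M)$. As $N$-$M$ bimodules, $H={}_\gamma L^2(N)\otimes_NL^2(M)\sim_wL^2(M)$. Hence $K_N\otimes_MH\sim_wK_N$. The hypotheses give $K_N\sim_wL^2(M)$ as $B$-$M$ bimodules. Therefore, as $B$-$M$ bimodules,
\[
H=L^2(M)\otimes_MH\sim_wK_N\otimes_MH\sim_wK_N\sim_wL^2(M).
\]
In particular ${}_BH_B\sim_wL^2(B)$. By Proposition \ref{bmo} there is a right $B$-linear isometry $V_2:L^2(B)\to L^2(M)$ with $\gamma(b)V_2=V_2b$ for $b\in B$. Choose a unit vector $\eta\in L^2(A)$ such that the isometry $V_1\zeta=\eta\otimes\zeta$ satisfies $V_1^*V_2\ne0$.

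Identify $B$ with $\tilde B=\{\operatorname{diag}(b,\gamma(b)):b\in B\}\subset M_2(M)$, and put $d=\operatorname{diag}(1,-1)$. The formula $[y_{pq}]\mapsto\frac12\sum_{p,q}V_p^*y_{pq}V_q$ defines a normal conditional expectation onto $\tilde B$ which is not invariant under $\Ad d$. Since $B$ and $\gamma(B)$ are tensor factors, there is also a faithful normal expectation onto $\tilde B$ which is invariant under $\Ad d$. Let $E$ be the average of the two. Then $E$ and $E\circ\Ad d$ are distinct faithful normal expectations onto $\tilde B$.

Such an expectation is determined by its restriction to the relative commutant $\tilde A=\tilde B'\cap M_2(M)$ \cite{CD75}. So $d$ is not central in $\tilde A$, that is, $e_{11}\tilde Ae_{22}\ne0$. The diagonal corners of $\tilde A$ are the properly infinite factors $A$ and $\gamma(A)$. Thus $e_{11}$ and $e_{22}$ are equivalent in $\tilde A$. This gives a unitary $u\in M$ such that $\Ad u\circ\gamma$ is the identity on $B$, and then $\Ad u\circ\gamma$ preserves $A=B'\cap M$.
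\end{proof}

\section{Main results}

\subsection{A modular obstruction to tensor decompositions}
We first show that the modular flow of $R$ splits into a left part and a right part, neither of which preserves the weight.

\begin{lem}\label{kappa}
There are commuting one-parameter groups $\alpha^-,\alpha^+$ of automorphisms of $R$, a weight $\psi$ on $R$ and a real number $\kappa\neq0$ with the following properties.
\begin{enumerate}
\item $\alpha^-_t$ is the identity on $R(-1,\infty)$, and $\alpha_t^+$ is the identity on $R(-\infty,1)$. For $0<t<1$ we have $\alpha^-_t=\sigma_t$ on $R(-\infty,-3)$ and $\alpha^+_t=\sigma_t$ on $R(2,\infty)$.
\item $\sigma^\psi_t=\alpha^-_t\alpha^+_t$.
\item $\psi\circ\alpha^-_{-t}=e^{\kappa t}\psi$ and $\psi\circ\alpha^+_{-t}=e^{-\kappa t}\psi$.
\end{enumerate}
\end{lem}

\begin{proof}
Take a smooth function $f$ with $f=1$ on $(-\infty,-2]$ and $f=0$ on $[-1,\infty)$. Near each endpoint of $\mathbb I$, the fields $f(x)\partial_x$ and $f(-x)\partial_x$ coincide with $X$ or with $0$. So they extend to smooth fields $Z^-$ and $Z^+$ on the circle, whose flows preserve $\mathbb I$ and commute there. Let $\alpha_t^\pm$ be the restriction of $\Ad e^{itT(Z^\pm)}$ to $R$. By (N3) these groups commute and satisfy (1).

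Put $g(x)=1-f(x)-f(-x)$ and $W=g\,\partial_x$, a field with compact support in $\mathbb I$. The unitary
\[
y_t=e^{itT(X-W)}e^{-itT(X)}
\]
acts trivially on the algebra of the complementary interval, so $y_t\in R$. The family $(y_t)$ is a continuous $\sigma$-cocycle. Let $\psi$ be the weight with $[D\psi:D\omega]_t=y_t$. Then (2) holds. Since $\alpha^-_r$ commutes with $\sigma^\psi$, we have $\psi\circ\alpha^-_{-r}=e^{\kappa(r)}\psi$ for an additive function $\kappa(\cdot)$. Since $\psi$ is $\sigma^\psi$-invariant, (3) will follow once this function is shown to be linear and nonzero.

Put $U_r=e^{irT(Z^-)}$, and let $\Delta_r$ be the relative modular operator of the state $\omega\circ\alpha^-_{-r}$ with respect to $\omega$. Then $\|\Delta_r^{1/2}\Omega\|=1$. By the chain rule,
\[
\Delta_r^{it}\Omega=[D(\omega\circ\alpha^-_{-r}):D\omega]_t\,\Omega=e^{it\kappa(r)}\alpha^-_r(y_t^*)\,y_t\Omega .
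\]
For $\xi\in\mathcal D$, the map $t\mapsto y_t\xi$ has norm derivative $-iT(W)\xi$ at $0$. Moreover
\[
\alpha^-_r(y_t^*)y_t\Omega-\Omega=\alpha^-_r(y_t^*)\big(y_t\Omega-U_ry_tU_r^*\Omega\big),
\]
and $\alpha_r^-(y_t^*)\to1$ strongly as $t\to0$. So $t\mapsto\Delta_r^{it}\Omega$ is norm differentiable at $0$, and $\Omega$ lies in the domain of $\log\Delta_r$. As $\langle T(W)\Omega,\Omega\rangle=0$, we obtain
\[
\langle(\log\Delta_r)\Omega,\Omega\rangle=\kappa(r)+h(r),\qquad\text{where } h(r)=\langle T(W)U_r^*\Omega,U_r^*\Omega\rangle .
\]
Jensen's inequality gives $\kappa(r)+h(r)\le\log\|\Delta_r^{1/2}\Omega\|^2=0$. By (N3), $h$ is smooth and $h(0)=0$. The additive function $\kappa(\cdot)$ is thus bounded above near $0$, hence of the form $\kappa(r)=\kappa r$. The function $\kappa r+h(r)$ has a maximum at $0$, so $\kappa=-h'(0)$.

It remains to compute $h'(0)$. Regard $f$ and $g$ as functions of $v=\log u$, and let dots denote derivatives in $v$. In the coordinate $u$ we have $Z^-=-2\pi uf\,\partial_u$ and $W=-2\pi ug\,\partial_u$. The first variation of the Schwarzian derivative along a flow is the third derivative of the field, and $(uf)'''=u^{-2}(\dddot f-\dot f)$. On the support of $\dot f$ we have $g=1-f$, and $f$ goes from $0$ to $1$ as $v$ increases. Hence
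\[
h'(0)=4\pi^2c_0\int_{\mathbb R}(\dddot f-\dot f)(1-f)\,dv=4\pi^2c_0\Big(0-\frac12\Big)\ne0.\qedhere
\]
\end{proof}

For a tensor product, such a rescaling is restricted as follows.

\begin{prop}\label{obst}
Let $M=A\ot B$ be a factor, let $\phi=\phi_A\otimes\phi_B$ be a faithful normal product state, let $\Psi$ be a weight on $M$, and let $t\in\mathbb R$. Suppose that $\beta,\beta'\in\Aut(M)$ and $\tau\in\Aut(M\ot M)$ satisfy
\begin{enumerate}
\item $\beta\equiv\sigma_t^{\phi_A}\otimes\id$, \ $\beta'\equiv\id\otimes\sigma_t^{\phi_B}$ \ and \ $\tau\equiv\F_A$;
\item $\beta\beta'=\beta'\beta=\sigma_t^\Psi$;
\item $\tau(\beta\otimes\id)\tau^{-1}=\id\otimes\beta$ \ and \ $\tau(\beta'\otimes\id)\tau^{-1}=\beta'\otimes\id$.
\end{enumerate}
If $\Psi\circ\beta^{-1}=\lambda\Psi$ with $\lambda>0$, then $\lambda^{it}=1$.
\end{prop}

\begin{proof}
Put $\vartheta=\sigma_t^{\phi_A}\otimes\id$ and $\vartheta'=\id\otimes\sigma_t^{\phi_B}$. Write $\beta=\Ad u\circ\vartheta$, $\beta'=\Ad v\circ\vartheta'$ and $\tau=\Ad w\circ\F_A$. Since $\beta$ and $\beta'$ commute, $u\vartheta(v)=\zeta\,v\vartheta'(u)$ for a scalar $\zeta$.

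We claim that $\zeta=1$. Conjugation by $\F_A$ takes $\vartheta\otimes\id$ to $\Theta=\id\otimes\vartheta$ and fixes $\Theta'=\vartheta'\otimes\id$. Put
\[
U=w\,\F_A(u\otimes1)\,\Theta(w^*),\qquad V=w\,\F_A(v\otimes1)\,\Theta'(w^*).
\]
Then
\[
U\Theta(V)=w\,\F_A(u\vartheta(v)\otimes1)\,\Theta\Theta'(w^*)=\zeta\,V\Theta'(U).
\]
On the other hand, (3) says that $\Ad U\circ\Theta=\id\otimes\beta$ and $\Ad V\circ\Theta'=\beta'\otimes\id$. So $U$ and $V$ are scalar multiples of $1\otimes u$ and $v\otimes1$, which gives $U\Theta(V)=V\Theta'(U)$. This proves the claim.

By (2), the unitary $d=[D\Psi:D\phi]_t$ satisfies $d=\zeta_0\,u\vartheta(v)=\zeta_0\,v\vartheta'(u)$ for a scalar $\zeta_0$. Also $\phi\circ\beta^{-1}=\phi\circ\Ad u^*$. Therefore
\[
\lambda^{it}d=[D(\Psi\circ\beta^{-1}):D\phi]_t=\beta(d)\,u\sigma_t^\phi(u^*)=u\,\vartheta\big(d\,\vartheta'(u^*)\big)=\zeta_0\,u\vartheta(v)=d.\qedhere
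\]
\end{proof}

\subsection{The factors $P(\bk)$}
Fix integers $k_1\le\cdots\le k_n$ with sum zero. For each $i$ take a set $\cE_i$ with $|k_i|$ elements. A \emph{wiring} is a bijection between $\bigsqcup_{k_i>0}\cE_i$ and $\bigsqcup_{k_i<0}\cE_i$. Fix one, and use it to identify both unions with a single set $\cE$. Thus each $e\in\cE$ lies in one $\cE_i$ with $k_i>0$ and in one $\cE_j$ with $k_j<0$. We will attach the left end of the wire $e$ to $i$ and its right end to $j$.

Let $\Gamma_i$ be the free group on generators $a_i$, $b_i$ and $g_{i,e}$ for $e\in\cE_i$, and let $1_i$ be its identity element. Put
\[
\Gamma=\Gamma_1\times\cdots\times\Gamma_n,\qquad L=\cE\sqcup\Gamma_1\sqcup\cdots\sqcup\Gamma_n,\qquad D=(R,\omega)^{\ot L}.
\]
Superscripts indicate the wires on which an element is placed or an automorphism acts. For $r>0$, let $C_i(r)$ be the region consisting of the following algebras: $R$ on each wire in $\Gamma_i$; on each wire in $\cE_i$, the algebra $R(-\infty,-r)$ if $k_i>0$ and $R(r,\infty)$ if $k_i<0$; and $\mathbb C$ on all other wires. Regions with different indices $i$ commute.

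For $g\in\Gamma_i$, let $\mathrm{sh}_g\in\Aut(D)$ permute the wires in $\Gamma_i$ by left translation and fix the others. Define an action $\theta$ of $\Gamma_i$ on $D$ by
\[
\theta_{a_i}=\mathrm{sh}_{a_i},\qquad\theta_{b_i}=\mathrm{sh}_{b_i},\qquad
\theta_{g_{i,e}}=\begin{cases}\mathrm{sh}_{g_{i,e}}\circ s_{-5}^{(e,1_i)}&\text{if }k_i>0,\\[2pt] \mathrm{sh}_{g_{i,e}}\circ\bar s_{5}^{\,(e,1_i)}&\text{if }k_i<0.\end{cases}
\]
This action is supported in $C_i(4)$. By Lemma \ref{loc} the $n$ actions commute, so they define an action of $\Gamma$. Checking on generators, we see that for each $g=(g_1,\dots,g_n)\in\Gamma$,
\begin{equation}\label{far}
\theta_g(a^{(h)})=a^{(g_ih)}\quad\text{for all $a\in R$ and all $h\in\Gamma_i$ outside a finite set depending on $g$.}
\end{equation}

\begin{definition}
Put $P=P(\bk)=D\rtimes_\theta\Gamma$ and $N_i=D\rtimes\prod_{j\ne i}\Gamma_j$, so that $P=N_i\rtimes\Gamma_i$. We write $u_g$ for the canonical unitaries, $E_D$ and $E_{N_i}$ for the canonical expectations, and $\varphi=\omega\circ E_D$.
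\end{definition}

\begin{prop}\label{rewire}
Any two wirings give isomorphic algebras, by an isomorphism which takes $N_i$ onto $N_i$ for every $i$.
\end{prop}

\begin{proof}
Regard $\cE$ as $\bigsqcup_{k_i>0}\cE_i$. It is enough to treat wirings which differ by a transposition $(e\,e')$ of $\cE$. For $k_i\ge0$ the two actions of $\Gamma_i$ are equal, and for $k_i<0$ they are conjugate by $\F^{(e,e')}$. The automorphism $\bar s^{\,(e,e')}$ agrees on $C_i(4)$ with the identity in the first case and with $\F^{(e,e')}$ in the second. By Lemma \ref{loc} it conjugates one action of $\Gamma$ to the other.
\end{proof}

\begin{prop}\label{full}
$P$ is a full factor of type \textup{III}$_1$.
\end{prop}

\begin{proof}
Let $(x_m)$ be a centralizing sequence. Limits are taken along an arbitrary free ultrafilter, and $\approx$ means that the difference tends $*$-strongly to $0$. We show in three steps that $x_m\approx\varphi(x_m)1$. Applied to constant sequences, this also shows that $P$ is a factor.

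For $F\subset\Gamma$, let $p_F$ be the projection onto $\bigoplus_{g\in F}L^2(D)u_g$. The quadratic form
\[
\xi\mapsto\lim_m\|p_F(\xi x_m)\|^2=\lim_m\|p_F(x_m\xi)\|^2
\]
on $L^2(D)$ is given by an operator commuting with both the left and the right action of the factor $D$. So it equals $\nu(F)\|\xi\|^2$ for a finitely additive finite measure $\nu$ on $\Gamma$. Replacing $\xi$ by $u_g\xi u_g^*$ shows that $\nu$ is invariant under conjugation. Nonabelian free groups are not inner amenable, so the image of $\nu$ on each $\Gamma_i$ is concentrated at $1_i$. Hence $\nu(\Gamma\setminus\{1\})=0$. The same applies to $(x_m^*)$, and so $x_m\approx E_D(x_m)$. We may thus assume that $x_m\in D$, and we have $\theta_g(x_m)\approx x_m$ for all $g$.

The group $\langle a_i,b_i\rangle$ preserves $\omega$ and acts freely on the nonempty finite subsets of $\Gamma_i$. Its representation on $L^2(D)\ominus L^2(R^{\ot(L\setminus\Gamma_i)})$ is therefore a multiple of the regular representation, which has no almost invariant vectors. Using this for every $i$, we may assume that $x_m\in R^{\ot\cE}$.

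Now fix $e\in\cE_i\cap\cE_j$ with $k_i>0>k_j$. Consider $R^{\ot\cE}\ot R$, and call the last wire $*$. The shifts fix $x_m$, so asymptotic invariance under $g_{i,e}$ and $g_{j,e}$ says that
\[
s_{-5}^{(e,*)}(x_m\otimes1)\approx x_m\otimes1\approx\bar s_5^{\,(e,*)}(x_m\otimes1).
\]
By \eqref{central}, $\bar s_5s_{-5}\equiv\bar ss=\F$. Inner automorphisms asymptotically fix centralizing sequences, so $\F^{(e,*)}(x_m\otimes1)\approx x_m\otimes1$. Applying $\omega$ on the wire $*$, we see that $x_m$ is asymptotically equal to its expectation onto $R^{\ot(\cE\setminus\{e\})}$. As this holds for every $e$, we get $x_m\approx\varphi(x_m)1$.

Finally, $D$ is a factor of type III$_1$, so its continuous core is a factor. The core of $P$ is the crossed product of that factor by the icc group $\Gamma$, hence again a factor. Thus $P$ is of type III$_1$.
\end{proof}

\begin{lem}\label{bic}
For every $i$ we have $K_{N_i}\subset_wL^2(P)$.
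\end{lem}

\begin{proof}
Let $\xi_0=\varphi^{1/2}$. Choose $a\in R$, entire analytic for $\sigma$, with $\omega(a)=0$ and $\omega(a^*a)=1$. For $h\in\Gamma_i$ put $\xi_h=a^{(h)}\xi_0$. By analyticity $\xi_h=\xi_0b^{(h)}$ for some $b\in R$, so $\|x\xi_h\|\le\|b\|\,\|x\xi_0\|$ for $x\in P$. We claim that
\[
\lim_{h\to\infty}\langle x\xi_hy,\xi_h\rangle=\langle E_{N_i}(x)\xi_0y,\xi_0\rangle\qquad\text{for all }x,y\in P.
\]
By the uniform bound, it suffices to take $x=du_g$ with $d\in D$ placed on finitely many wires. By \eqref{far}, for $h$ outside a finite set,
\[
a^{(h)*}\,x\,a^{(h)}=d\,a^{(h)*}a^{(g_ih)}u_g .
\]
This tends $\sigma$-weakly to $x$ if $g_i=1_i$ and to $0$ otherwise, which proves the claim. The limit is the coefficient of a cyclic vector of $K_{N_i}$.
\end{proof}

\subsection{Partial flips and partial modular automorphisms}
An index $i$ with $k_i\ne0$ will not correspond to a tensor factor. It nevertheless has its own flip and its own modular automorphisms. With $\psi$ and $\kappa$ as in Lemma \ref{kappa}, define a weight on $P$ by
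\[
\Psi=\big(\psi^{\otimes\cE}\otimes\omega^{\otimes(L\setminus\cE)}\big)\circ E_D .
\]

\begin{prop}\label{vertex}
Let $0<t<1$. There are $\tau_1,\dots,\tau_n\in\Aut(P\ot P)$ and commuting $\beta_1,\dots,\beta_n\in\Aut(P)$ with the following properties.
\begin{enumerate}
\item $\tau_1\cdots\tau_n=\F$ and $\beta_1\cdots\beta_n=\sigma^\Psi_t$.
\item $\Psi\circ\beta_i^{-1}=e^{\kappa tk_i}\Psi$.
\item $\tau_i(\beta_i\otimes\id)\tau_i^{-1}=\id\otimes\beta_i$. For $j\ne i$, $\tau_i$ commutes with $\beta_j\otimes\id$ and with $\id\otimes\beta_j$.
\item $\beta_i$ and $\tau_i$ restrict to weakly inner automorphisms of $N_i$ and $N_i\ot N_i$, respectively.
\end{enumerate}
\end{prop}

\begin{proof}
Let $M_i\subset P$ be generated by $C_i(1)$ and the $u_g$ with $g\in\Gamma_i$. The algebras $D,M_1,\dots,M_n$ generate $P$.

\emph{Definition of $\tau_i$.} Each wire occurs twice in $D\ot D$. Let $\tau_i$ act on the two copies of a wire $\ell$ by $\F$ if $\ell\in\Gamma_i$, by $s$ if $\ell\in\cE_i$ and $k_i>0$, by $\bar s$ if $\ell\in\cE_i$ and $k_i<0$, and trivially otherwise. Then $\tau_i$ is the flip on $C_i(1)^{\ot2}$ and the identity on $C_j(1)^{\ot2}$ for $j\ne i$. By Lemma \ref{loc}, conjugation by $\tau_i$ exchanges $\theta_g\otimes\id$ and $\id\otimes\theta_g$ for $g\in\Gamma_i$, and fixes both for $g\in\Gamma_j$ with $j\neq i$. So $\tau_i$ extends to an automorphism of $P\ot P$ which is the flip on $M_i\ot M_i$ and the identity on the other $M_j\ot M_j$. Since $\bar ss=\F$ and the negative $k_i$ come first, $\tau_1\cdots\tau_n=\F$.

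\emph{Definition of $\beta_i$.} On $D$, let $\beta_i$ act by $\sigma_t$ on the wires in $\Gamma_i$. On the wires in $\cE_i$ let it act by $\alpha_t^-$ if $k_i>0$ and by $\alpha_t^+$ if $k_i<0$, and let it fix all other wires. It is supported in $C_i(1)$ and agrees with $\sigma_t$ on $C_i(3)$.

For $g\in\Gamma_i$ we have $\sigma^\varphi_t(u_g)=w_gu_g$ with $w_g\in\mathcal U(D)$. The automorphism $\Ad w_g=\sigma_t\theta_g\sigma_{-t}\theta_g^{-1}$ of $D$ is supported in $C_i(3)$, so $w_g\in C_i(3)$. In particular, $w_g$ is fixed by $\Gamma_j$ for $j\ne i$. By Lemma \ref{loc},
\[
\beta_i\theta_g\beta_i^{-1}=\sigma_t\theta_g\sigma_{-t}=\Ad w_g\circ\theta_g\qquad\text{for } g\in\Gamma_i,
\]
and $\beta_i$ commutes with the actions of the other $\Gamma_j$. Hence $\beta_i$ extends to an automorphism of $P$, commuting with $E_D$, such that $\beta_i(u_g)=w_gu_g$ for $g\in\Gamma_i$ and $\beta_i(u_g)=u_g$ for $g\in\Gamma_j$, $j\ne i$. It preserves $M_i$ and is the identity on the other $M_j$.

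\emph{The relations.} The commutation of the $\beta_i$ and the identities in (3) hold on $D$ and $D\ot D$ by Lemma \ref{loc}. They hold on each $M_l$ and $M_l\ot M_l$ by the descriptions just given. So they hold everywhere. Property (2) follows from Lemma \ref{kappa}(3).

Let $Y=[D\Psi:D\varphi]_t=y_t^{\otimes\cE}$, where $y_t=[D\psi:D\omega]_t$. On $D$ we have $\beta_1\cdots\beta_n=\Ad Y\circ\sigma_t$ by Lemma \ref{kappa}(2). By Lemma \ref{kappa}(1), $\Ad y_t=\alpha_t^-\alpha_t^+\sigma_{-t}$ is the identity on $R(-\infty,-3)$ and on $R(3,\infty)$. Thus $Y\in C_i(3)^c$ for every $i$, and $Y$ commutes with $w_g$ and $u_g$ for $g\in\Gamma_i$. It follows that $\sigma_t^\Psi(u_g)=w_gu_g=\beta_1\cdots\beta_n(u_g)$. This completes (1).

\emph{Proof of \textup{(4)}.} We treat $\beta_i$ with $k_i\ge0$. The injective factor $R^{\ot\Gamma_i}$ is a tensor factor of $N_i$. The restriction of $\beta_i$ to $N_i$ is the product of an automorphism of this tensor factor, which is weakly inner, and an automorphism $\gamma$ with two properties: it fixes the canonical unitaries of $N_i$, and on $D$ it is supported in the region $H=R(-\infty,1)^{\ot\cE_i}$. It suffices to show that any such $\gamma$ is weakly inner.

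For $m\in\mathbb N$, the automorphism $\sigma_{-m}\gamma\sigma_m$ of $D$ is supported in $H_m=\sigma_{-m}(H)\subset H$. By \eqref{central} and Lemma \ref{loc}, it equals $\Ad v_m\circ\gamma$ for a unitary $v_m\in H$. Since $H\subset C_j(4)^c$ for $j\ne i$, the automorphism $\gamma_m=\Ad v_m\circ\gamma$ of $N_i$ still fixes the canonical unitaries. These unitaries and $\bigcup_mH_m^c$ generate a dense $*$-subalgebra of $N_i$, by (N2). Let $a,b$ lie in this subalgebra and let $x\in N_i$. For large $m$, $\gamma_m$ fixes $a$ and $b$, so by (N1)
\[
\varphi(a\gamma_m(x)b)=\varphi(\gamma_m(axb))=(\omega\circ\gamma)\big(\sigma_m(E_D(axb))\big)\longrightarrow\varphi(axb).
\]
Hence $v_m\gamma(x)v_m^*\to x$ $\sigma$-weakly for every $x\in N_i$, which gives $L^2(N_i)\subset_w{}_\gamma L^2(N_i)$. The same holds for $\gamma^{-1}$, and fusing with ${}_\gamma L^2(N_i)$ gives the reverse weak containment.

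For $k_i<0$, use the half-lines $(-1,\infty)$ and translate to the right. For $\tau_i$, the same proof applies to $N_i\ot N_i$, with every wire taken twice.
\end{proof}

\subsection{Classification of the tensor decompositions of $P(\bk)$}

\begin{proof}[Proof of Theorem \ref{B}]
By Proposition \ref{full}, $P=P(\bk)$ is a full factor of type III$_1$. Let $S$ be neutral. Then there is a wiring in which no wire of $\cE$ joins $S$ to $S^c$. For this wiring, $\prod_{i\in S}\Gamma_i$ and $\prod_{i\notin S}\Gamma_i$ act on complementary sets of wires, so the crossed product is $P(\bk_S)\ot P(\bk_{S^c})$. Proposition \ref{rewire} transports this to a decomposition $P=P_S\ot P_{S^c}$, with $P_S\subset N_i$ for $i\notin S$. This proves (1).

Now let $P=A\ot B$. Both factors are full. One of them is of type III and so splits off a copy of $\mathbb B$. Moving this copy to the other side does not change the stable unitary conjugacy classes. We may thus assume that $A$ and $B$ are properly infinite. Put
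\[
S=\{i: B\lessdot_PN_i\}.
\]
By Proposition \ref{dich}, $A\lessdot_PN_i$ for $i\notin S$. Fix $0<t<1$ and take $\beta_i,\tau_i$ from Proposition \ref{vertex}.

Let $i\in S$. By Lemma \ref{bic} and Proposition \ref{vertex}(4), Lemma \ref{inner} applies to $\beta_i$ and $N_i\subset P$. Taking tensor squares of the weak containments, we see that it also applies to $\tau_i$ and $N_i\ot N_i\subset(A\ot A)\ot(B\ot B)$. Hence the class of $\beta_i$ lies in $\Out(A)\times\{1\}$, and the class of $\tau_i$ lies in $\Out(A\ot A)\times\{1\}$. In the same way, for $i\notin S$ these classes lie in $\{1\}\times\Out(B)$ and $\{1\}\times\Out(B\ot B)$.

Define, with products taken in increasing order,
\[
\beta=\prod_{i\in S}\beta_i,\qquad\beta'=\prod_{i\notin S}\beta_i,\qquad\tau=\prod_{i\in S}\tau_i .
\]
Choose faithful normal states $\phi_A$ and $\phi_B$. Proposition \ref{vertex}(1) gives $\beta\beta'\equiv\sigma_t^{\phi_A}\otimes\sigma_t^{\phi_B}$ and $\tau_1\cdots\tau_n=\F_A\F_B$. Comparing coordinates in the products of outer automorphism groups, we obtain
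\begin{equation}\label{ident}
\beta\equiv\sigma_t^{\phi_A}\otimes\id,\qquad\beta'\equiv\id\otimes\sigma_t^{\phi_B},\qquad\tau\equiv\F_A .
\end{equation}
Together with Proposition \ref{vertex}, this verifies the hypotheses of Proposition \ref{obst}, with $\lambda=\exp(\kappa t\sum_{j\in S}k_j)$. Therefore
\[
\exp\Big(i\kappa t^2\sum_{j\in S}k_j\Big)=1 .
\]
The set $S$ does not depend on $t\in(0,1)$, and $\kappa\ne0$. So $S$ is neutral.

The isomorphisms of Proposition \ref{rewire} preserve the subalgebras $N_i$, and hence the set $S$. We may therefore apply \eqref{ident} in the wiring used to define $P_S$. In that wiring $\tau=\F_{P_S}$ by construction. Thus $\F_A\equiv\F_{P_S}$, and composing with $\F$ gives $\F_B\equiv\F_{P_{S^c}}$. By Proposition \ref{flip}, $A\sim P_S$ and $B\sim P_{S^c}$.

For uniqueness, suppose that $P_S\sim P_{S'}$ and $i\in S\setminus S'$. Then $P_S\prec_PP_{S'}\subset N_i$, so $K_{N_i}$ contains $L^2(P_S)$ as a $P_S$-$P_S$ bimodule. The unitary $u_{a_i}$ lies in the centralizer of the canonical state of $P_S$. Hence it commutes with a nonzero vector of $K_{N_i}=\ell^2(\Gamma_i)\otimes L^2(P)$. This is impossible, since conjugation by $u_{a_i}$ translates the first coordinate by an element of infinite order. So $S\subset S'$, and by symmetry $S=S'$.
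\end{proof}

\begin{proof}[Proofs of Theorem \ref{A} and Corollary \ref{C}]
Call a nonempty list with sum zero \emph{minimal} if it has no proper nonempty sublist with sum zero. Suppose that $P(\bk)=A\ot B$, and let $S$ be given by Theorem \ref{B}. If $S=\emptyset$, then $A$ is of type I. Otherwise $A$ is stably isomorphic to the type III factor $P(\bk_S)$, and hence isomorphic to it. The same holds for $B$ and $S^c$. So $P(\bk)$ is prime if and only if $\bk$ is minimal. By induction, $P(\bk)$ is a tensor product of $m$ prime factors if and only if $\bk$ can be partitioned into $m$ minimal lists.

For Theorem \ref{A}, put $m=n-1$. The lists $(m,-1,\dots,-1)$ and $(-m,1,\dots,1)$, each of length $m+1$, are minimal. Their union is also the union of $(m,-m)$ and $m$ copies of $(1,-1)$. Therefore
\[
P(m,-1,\dots,-1)\ot P(-m,1,\dots,1)\cong P(m,-m)\ot P(1,-1)^{\ot m},
\]
and all the factors shown are prime.

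Kainrath \cite{Ka99} proved that, for every infinite abelian group and every nonempty finite set $\mathcal L\subset\{2,3,\dots\}$, some list in the group with sum zero can be partitioned into $m$ minimal lists exactly when $m\in\mathcal L$. The case of $\mathbb Z$ gives Corollary \ref{C}(1).

For (2), consider $P(2,-1,-1)\ot P(-2,1,1)$ and the tensor factor $P_S\cong P(1,-1)$, where $S$ takes a $-1$ from the first list and a $1$ from the second. By Theorem \ref{B}, every tensor factor of either of the two displayed factors is stably unitarily conjugate to some $P_{S'}$ with $S'$ inside one list. By uniqueness, none is stably unitarily conjugate to $P_S$.

For (3), take the minimal list $\bk=(n-1,-1,\dots,-1)$. Since $R\cong R^{\ot\cE}$, tensoring $P(\bk)$ with $R$ amounts to adding, for each $e\in\cE$, a new wire $e'$ on which $\Gamma$ acts trivially. Conjugate the action by $\prod_e\bar s^{\,(e,e')}$. As in Proposition \ref{rewire}, the groups with $k_i<0$ now use the wires $e'$, while the group with $k_i>0$ still uses the wires $e$. So the $n$ groups act on disjoint sets of wires, and the crossed product is a tensor product of $n$ factors. The $i$-th of them contains $L(\langle a_i,b_i\rangle)$ with expectation, and hence is not injective.
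\end{proof}

\end{document}
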